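\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{A Suita inequality and effective pointwise lower bounds\\ on average for cusp forms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\Gamma$ be a Fuchsian group of finite covolume $V$ with spectral gap $\lambda$, and let $S_2^\Gamma(z)=\sum_j|f_j(z)|^2\,\mathrm{Im}(z)^2$, where $f_j$ runs through an orthonormal basis of the cusp forms of weight two. We show that, as soon as $\lambda V>8\pi$, the function $S_2^\Gamma$ satisfies an analogue of Suita's inequality for open Riemann surfaces, with an asymptotically sharp constant. This gives effective lower bounds which match the upper bounds at each point of the thick part and throughout the cusps. In particular, on compact Riemann surfaces of large genus with systole and spectral gap bounded below, the canonical metric is uniformly equivalent to the hyperbolic metric and has uniformly pinched negative curvature. Without the spectral gap the equivalence fails.
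\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}
Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be a Fuchsian group whose quotient $M=\Gamma\backslash\mathbb H$ has finite volume $V$. For an orthonormal basis $\{f_j\}$ of the cusp forms of weight two, put
\begin{align*}
S_2^\Gamma(z):=\sum_j|f_j(z)|^2\,\mathrm{Im}(z)^2 .
\end{align*}
Up to normalization, this is the ratio of the canonical volume form of Arakelov theory to the hyperbolic volume form. Friedman, Jorgenson, and Kramer~\cite{FJK19} gave effective bounds for its supremum. To compare the two metrics one also needs a lower bound at every point. For compact $M$ this is a quantitative form of the fact that the canonical system has no base points, and we shall see that it cannot be read off from the local geometry.

Let $\lambda>0$ be the bottom of the spectrum of the hyperbolic Laplacian on the orthogonal complement of the constants in $L^2(M)$. We set
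\begin{align*}
\kappa:=\frac{8\pi}{\lambda V}\qquad\text{and}\qquad\varepsilon(s):=4\arsinh\sqrt{\frac{s}{2-2s}}+\frac s2\quad(0\le s<1);
\end{align*}
the function $\varepsilon$ is increasing, and $\varepsilon(s)\le5\sqrt s$ for $s\le1/2$. Let $g(z,z')$ be the hyperbolic Green's function of $M$ and $g(z,z)$ its regularized value on the diagonal. We also need a correction term $\beta(z)$, which is at most the mean value of $|g(z,\cdot)|$ over $M$. The precise definitions are in Section~\ref{s2}.

\medskip
\textbf{Theorem A.} \emph{Let $\Gamma$ be cofinite with $\lambda V>8\pi$. Then every non-elliptic point $z$ satisfies}
\begin{align*}
S_2^\Gamma(z)\ge\frac1{4\pi}\exp\big(-2g(z,z)-4\beta(z)-\varepsilon(\kappa)\big).
\end{align*}

Since $e^{-g(z,z)}$ is a logarithmic capacity, this is an inequality of Suita's type. It is the case of degree one of Theorem~\ref{main}, which treats arbitrary effective divisors of degree less than $\lambda V/(8\pi)$. Estimating the Green's function leads to two-sided bounds in which $\lambda$ and $V$ are the only global quantities. For $\xi>0$ we write
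\begin{align*}
\delta(\xi):=\xi+\sqrt{2\kappa\xi}+\varepsilon(\kappa).
\end{align*}

\textbf{Theorem B.} \emph{Let $\Gamma$ be cofinite with $\lambda V>8\pi$.}
\begin{enumerate}
\item[(1)] \emph{If the injectivity radius at $z$ is at least $r>0$, then, with $\xi=1/(\lambda\sinh^2(r/2))$,}
\begin{align*}
e^{-\delta(\xi)}\,\frac{\coth^2(r/2)}{4\pi}\le S_2^\Gamma(z)\le\frac{\coth^2(r/2)}{4\pi}.
\end{align*}
\item[(2)] \emph{If $\sigma$ is a scaling matrix of a cusp and $y=\mathrm{Im}(\sigma^{-1}z)\ge2$, then, with $\xi=52\pi/\lambda$,}
\begin{align*}
e^{-\delta(\xi)}\,\frac{\pi y^2}{\sinh^2(2\pi(y-1))}\le S_2^\Gamma(z)\le\frac{\pi y^2}{\sinh^2(2\pi(y-1))}.
\end{align*}
\end{enumerate}

The radius $r$ need not be large. If $r\to\infty$ while $\lambda$ stays bounded below, both bounds in (1) tend to $1/(4\pi)$, so the constant in Theorem~A cannot be increased. For congruence groups the bounds become absolute; see Corollary~\ref{cong}.

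For compact $M$ we normalize the canonical metric as $\dd s^2_{\mathrm{can}}:=4\pi S_2^\Gamma\,\dd s^2_\hyp$. We write $g_\Gamma$ for the genus of $M$ and $\ell_\Gamma$ for its systole.

\medskip
\textbf{Theorem C.} \emph{For cocompact and torsionfree groups $\Gamma$ the following statements hold.}
\begin{enumerate}
\item[(1)] \emph{Suppose $\lambda(g_\Gamma-1)\ge8$, and put $C_\Gamma:=\exp\big(2+2/(\lambda\sinh^2(\ell_\Gamma/4))\big)$. Then}
\begin{align*}
C_\Gamma^{-1}\coth^2(\ell_\Gamma/4)\,\dd s^2_\hyp\le\dd s^2_{\mathrm{can}}\le\coth^2(\ell_\Gamma/4)\,\dd s^2_\hyp ,
\end{align*}
\emph{and the Gaussian curvature of $\dd s^2_{\mathrm{can}}$ lies everywhere between $-C_\Gamma^2$ and $-C_\Gamma^{-2}$.}
\item[(2)] \emph{There are constants $\ell_0,C_0>0$ and, for every odd $n\ge3$, a group $\Gamma$ with}
\begin{align*}
g_\Gamma=n,\qquad\ell_\Gamma\ge\ell_0,\qquad\min_{z}S_2^\Gamma(z)\le C_0/n .
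\end{align*}
\end{enumerate}

These results concern the average over a basis. They do not advance the sup-norm problem for individual Hecke eigenforms, which is the deeper question in the subject. Nor do we claim that the threshold $8\pi$ is optimal for hyperbolic surfaces.

\subsection{Results related to this paper}
Upper bounds for $S_2^\Gamma$ were first needed in the Arakelov theory of modular curves~\cite{AU,MU}. Jorgenson and Kramer~\cite{JK04} proved a bound which is uniform over all finite covers of a fixed surface. It was extended to higher weights in~\cite{FJK16}, and effective bounds followed in~\cite{FJK19}. The lower bounds in the last two papers concern the supremum only. The upper bounds in Theorem~B are instances of the sub-mean value inequality and are not new; for the one in part~(1), see~\cite[Remark~3.8]{Delta}. When the injectivity radius is very large, the canonical metric can be approached by perturbation from the hyperbolic plane, as in Kazhdan's theorem on towers of normal covers~\cite{Rhodes,McMullen}. Our argument is not perturbative, and it applies at points of any injectivity radius. On a fixed curve, the curvature of the canonical metric is nonpositive and vanishes only at the Weierstrass points of hyperelliptic curves~\cite{Lewittes}.

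Suita~\cite{Suita} conjectured that the Bergman kernel $K$ and the logarithmic capacity $c$ of an open Riemann surface satisfy $\pi K\ge c^2$. This was proved by B\l ocki~\cite{Blocki} for plane domains and by Guan and Zhou~\cite{GZ} in general, through the $L^2$ extension theorem with optimal constant; see also~\cite{BL}. Those proofs use a negative subharmonic Green's function, which does not exist on a surface of finite volume. We use Dirichlet's principle and the degree of a map to the sphere instead. This also gives a short proof of the theorem of B\l ocki and Guan--Zhou.

The spectral gap enters through Hersch's balancing argument~\cite{Hersch}. Yang and Yau~\cite{YY} used it to prove that a non-constant meromorphic function has degree at least $\lambda V/(8\pi)$; for modular curves see~\cite{Abramovich}. Lemma~\ref{balance} is their argument, applied to a function which need not be meromorphic, and Theorem~\ref{main} is a quantitative form of their result.

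\subsection{Outline of the paper}
Section~\ref{s2} fixes the notation. Section~\ref{s3} proves the basic inequality in terms of the Green's function, which is then estimated in Section~\ref{s4}. Theorems A, B, and C are deduced in Section~\ref{s5}. The appendix treats open surfaces.

\section{Preliminaries}\label{s2}

\subsubsection*{Quotient spaces.}
Let $\overline M$ be the compact Riemann surface obtained from $M$ by adding the cusps, and let $M^\circ\subset M$ be the set of non-elliptic points. At $z\in M^\circ$, which we identify with a lift to $\mathbb H$, we use the local coordinate
\begin{align*}
w_z(z'):=\frac{z'-z}{z'-\bar z},\qquad\text{so that}\qquad|w_z(z')|=\tanh\big(\mathrm{dist}_\hyp(z,z')/2\big).
\end{align*}
The hyperbolic volume form is $\mu_\hyp$, and $\langle v\rangle:=V^{-1}\int_Mv\,\mu_\hyp$ denotes the mean value of a function $v$. Gradients and the area element $\dd A$ are Euclidean and are taken in any local holomorphic coordinate.

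\subsubsection*{Spectral gap.}
The Dirichlet form $\D(v_1,v_2):=\int_M\nabla v_1\cdot\nabla v_2\,\dd A$ is conformally invariant. We put $\D(v):=\D(v,v)$ and let $\W$ be the space of real $v\in L^2(M)$ with $\D(v)<\infty$. It is the form domain of the Laplacian, it contains the Lipschitz functions on $\overline M$, and it is contained in the Sobolev space $W^{1,2}(\overline M)$. By the definition of $\lambda$,
\begin{align}\label{poincare}
\lambda V\,\big\langle(v-\langle v\rangle)^2\big\rangle\le\D(v)\qquad(v\in\W).
\end{align}
A \emph{weight} is a measurable function $\psi$ on $M$ with $0\le\psi\le2$ and $\langle\psi\rangle=1$. Since $|\psi-1|\le1$, inequality~\eqref{poincare} gives
\begin{align}\label{weight}
|\langle\psi v\rangle-\langle v\rangle|\le\sqrt{\D(v)/(\lambda V)}\qquad(v\in\W).
\end{align}

\subsubsection*{Cusp forms of weight two.}
The map $f\mapsto f(z)\,\dd z$ identifies the cusp forms of weight two with the holomorphic differentials on $\overline M$. The Petersson norm becomes $\|\omega\|^2=\int|\omega/\dd w|^2\,\dd A$, and we use the same norm for $(0,1)$-forms. Let $\{\omega_j\}$ be the orthonormal basis corresponding to $\{f_j\}$. At $z\in M^\circ$ we expand $\omega=\sum_{n\ge1}a_n(\omega)\,w_z^{n-1}\dd w_z$ and define
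\begin{align*}
K_n(z):=\max\big\{|a_n(\omega)|^2\ \big|\ \|\omega\|\le1,\ a_1(\omega)=\dots=a_{n-1}(\omega)=0\big\}.
\end{align*}
As $|\dd w_z/\dd z'|=1/(2\,\mathrm{Im}(z))$ at $z'=z$, we have $K_1(z)=4S_2^\Gamma(z)$. The norm of a linear form on the common kernel of others is its distance from their span, so that
\begin{align}\label{dual}
K_n(z)=\min_{b_1,\dots,b_{n-1}\in\mathbb C}\ \sum_j\Big|a_n(\omega_j)+\sum_{l<n}b_l\,a_l(\omega_j)\Big|^2 .
\end{align}

\subsubsection*{Hyperbolic Green's function.}
For $z\in M^\circ$, let $g_z=g(z,\cdot)$ be $2\pi$ times the constant term at $s=1$ of the resolvent kernel of weight zero. The function $g_z+\log|w_z|$ is smooth near $z$, and away from $z$ the function $g_z$ agrees with an element of $\W$. Moreover, $\langle g_z\rangle=0$ and
\begin{align}\label{green}
\D(g_z,v)=2\pi\big(v(z)-\langle v\rangle\big)
\end{align}
for all $v\in\W$ which are Lipschitz near $z$. We define
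\begin{align*}
g(z,z):=\lim_{z'\to z}\big(g(z,z')+\log|w_z(z')|\big),\qquad\beta(z):=\sup_{\psi\text{ a weight}}\big(-\langle\psi g_z\rangle\big).
\end{align*}
From $\langle\psi g_z\rangle=\langle(\psi-1)g_z\rangle$ we see that $0\le\beta(z)\le\langle|g_z|\rangle$.

\section{A lower bound for the Mittag-Leffler obstruction}\label{s3}
Throughout this section we fix distinct points $z_1,\dots,z_m\in M^\circ$, the coordinates $w_i:=w_{z_i}$, and principal parts
\begin{align*}
P_i=c_i\,w_i^{-n_i}+\sum_{1\le l<n_i}c_{i,l}\,w_i^{-l}\qquad(c_i\ne0,\ n_i\ge1).
\end{align*}
We put $d:=n_1+\dots+n_m\ge1$ and define $N\ge0$ by
\begin{align*}
N^2:=\sum_j\Big|\sum_i\Res_{z_i}(P_i\,\omega_j)\Big|^2 .
\end{align*}
The number $N$ vanishes exactly when the $P_i$ are the principal parts of a meromorphic function on $\overline M$. Our goal is to bound it from below under the assumption
\begin{align}\label{hyp}
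d\kappa<1,\qquad\text{that is,}\qquad\lambda V>8\pi d .
\end{align}

\subsection{A harmonic function with prescribed poles}

\begin{lem}\label{harm}
There is a complex-valued harmonic function $h$ on $\overline M\setminus\{z_1,\dots,z_m\}$ such that each $h-P_i$ is smooth at $z_i$ and $\|\bar\partial h\|=\pi N$. It extends to a smooth map $\overline M\to\mathbb P^1$ of degree $d$.
\end{lem}
\begin{proof}
Choose a function $h_0$ which is smooth off the $z_i$ and equals $P_i$ near $z_i$. Then $\bar\partial h_0$ extends by zero to a smooth form. By the Hodge decomposition, $\bar\partial h_0=\bar\eta+\bar\partial v$ with $\eta$ holomorphic and $v$ smooth. The function $h:=h_0-v$ satisfies $\bar\partial h=\bar\eta$ and is therefore harmonic. For holomorphic $\omega$, Stokes' theorem gives
\begin{align}\label{stokes}
\int_{\overline M}\bar\eta\wedge\omega=\int_{\overline M}\bar\partial h_0\wedge\omega=-2\pi\sqrt{-1}\,\sum_i\Res_{z_i}(P_i\,\omega).
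\end{align}
The left-hand side is $2\sqrt{-1}$ times the inner product of $\omega$ and $\eta$, so $\|\eta\|=\pi N$.

Near $z_i$ we have $1/h=w_i^{n_i}/(w_i^{n_i}h)$, where the denominator is smooth and non-zero. So $h$ extends smoothly and has local degree $n_i$ at $z_i$. The $z_i$ are the only preimages of $\infty$, and hence the degree is $d$.
\end{proof}

\subsection{The balancing lemma}
The next lemma says that a large part of $M$ is mapped by $h$ into a disc whose radius is controlled by $N$.

\begin{lem}\label{balance}
Assume~\eqref{hyp}. Then there are $a\in\mathbb C$ and $t>0$ such that
\begin{align*}
\psi:=\frac{2t^2}{t^2+|h-a|^2}\quad\text{is a weight}\qquad\text{and}\qquad t^2\le\frac{16\pi^2N^2}{\lambda V-8\pi d}.
\end{align*}
In particular, $N>0$.
\end{lem}
\begin{proof}
Since $h$ is real-analytic and non-constant off its poles, the finite measure $h_*\mu_\hyp$ has no atoms. By Hersch's lemma~\cite{Hersch,YY}, any such measure on the unit sphere can be moved by a M\"obius transformation so that its center of mass is the origin. Up to a rotation of the sphere, this transformation has the form $\zeta\mapsto(\zeta-a)/t$ with $t>0$.

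Let $(x_1,x_2,x_3)$ be the image of $(h-a)/t$ under inverse stereographic projection. Then $\langle x_l\rangle=0$ and $x_1^2+x_2^2+x_3^2=1$, and $\psi=1-x_3$ is a weight. With $\varrho:=2t/(t^2+|h-a|^2)\le2/t$, we have
\begin{align*}
\sum_l|\nabla x_l|^2=2\varrho^2\big(|h_w|^2+|h_{\bar w}|^2\big)=2\varrho^2\big(|h_w|^2-|h_{\bar w}|^2\big)+4\varrho^2|h_{\bar w}|^2 .
\end{align*}
The first term on the right is twice the pull-back of the spherical area form, so its integral is $8\pi d$. Applying~\eqref{poincare} to the three functions $x_l$, we obtain
\begin{align*}
\lambda V\le\sum_l\D(x_l)\le8\pi d+\frac{16\pi^2N^2}{t^2},
\end{align*}
which is the assertion.
\end{proof}

\subsection{The energy lemma}
We keep the assumption~\eqref{hyp} and introduce
\begin{align*}
\tau:=N\sqrt{\pi/d},\qquad H:=\frac{h-a}{\tau},\qquad u:=\arsinh\frac{|H|}2 .
\end{align*}
The number $\tau$ is chosen so that $\|\bar\partial H\|^2=\pi d$. The definition of $u$ is suggested by the unit disc, where $H=1/w-\bar w$ yields the Green's function $u=-\log|w|$. The function $u$ is Lipschitz on $\overline M$ away from the $z_i$. Near $z_i$, the function $u+n_i\log|w_i|$ is smooth, with value $\log(|c_i|/\tau)$ at $z_i$. Let $M_\rho$ be the complement in $\overline M$ of the discs $\{|w_i|<\rho\}$.

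\begin{lem}\label{energy}
As $\rho\to0$, we have
\begin{align*}
\int_{M_\rho}|\nabla u|^2\,\dd A\le2\pi\sum_in_i\Big(\log\frac{|c_i|}\tau-n_i\log\rho\Big)+o(1).
\end{align*}
\end{lem}
\begin{proof}
Almost everywhere, $2\cosh(u)\,|\nabla u|=\big|\nabla|H|\big|\le|H_w|+|H_{\bar w}|$. We combine this with
\begin{align*}
\big(|H_w|+|H_{\bar w}|\big)^2\le(1+e^{-2u})|H_w|^2+(1+e^{2u})|H_{\bar w}|^2
\end{align*}
and with $4\cosh^2(u)=(1+e^{2u})(1+e^{-2u})$. The result is
\begin{align}\label{pointwise}
|\nabla u|^2\le\frac{|H_w|^2}{1+e^{2u}}+\frac{|H_{\bar w}|^2}{1+e^{-2u}}=\frac{|H_w|^2-|H_{\bar w}|^2}{1+e^{2u}}+|H_{\bar w}|^2 .
\end{align}
The integral of the last term over $M_\rho$ is at most $\pi d$.

The first term on the right contains the Jacobian of $H$ and can be integrated exactly. Write $\zeta=2\sinh(s)\,e^{\sqrt{-1}\,\vartheta}$ on the target plane. Then
\begin{align*}
\frac{\dd A(\zeta)}{1+e^{2s}}=(1-e^{-2s})\,\dd s\wedge\dd\vartheta=\dd\theta,\qquad\text{where}\qquad\theta:=\Big(s-\frac{1-e^{-2s}}2\Big)\dd\vartheta .
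\end{align*}
The bracket is an analytic function of $s$ vanishing to second order at $0$, so $\theta$ is of class $C^1$ on all of $\mathbb C$. The circle $|w_i|=\rho$ is traversed clockwise as part of $\partial M_\rho$. On it we have
\begin{align*}
u=\log(|c_i|/\tau)-n_i\log\rho+O(\rho),\qquad\dd\arg H=(-n_i+O(\rho))\,\dd\arg w_i .
\end{align*}
Stokes' theorem now gives
\begin{align*}
\int_{M_\rho}H^*\dd\theta=2\pi\sum_in_i\Big(\log\frac{|c_i|}\tau-n_i\log\rho-\frac12\Big)+o(1).
\end{align*}
The terms $-1/2$ contribute $-\pi d$, which cancels the bound for the last term in~\eqref{pointwise}.
\end{proof}

\subsection{Comparison with the Green's function}

\begin{thm}\label{main}
If $\lambda V>8\pi d$, then
\begin{align*}
N^2\ge\frac d\pi\,\prod_i|c_i|^{2n_i/d}\,\exp\Big(-\frac2d\sum_{i,l}n_in_l\,g(z_l,z_i)-4\sum_in_i\,\beta(z_i)-\varepsilon(d\kappa)\Big).
\end{align*}
\end{thm}
\begin{proof}
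Put $G:=\sum_in_i\,g_{z_i}$ and $G_i:=\sum_ln_l\,g(z_l,z_i)$. The function $G+n_i\log|w_i|$ is smooth near $z_i$, with value $G_i$ at $z_i$. Hence $F:=u-G$ belongs to $\W$, is smooth near the $z_i$, and satisfies
\begin{align}\label{Fvalue}
F(z_i)=\log(|c_i|/\tau)-G_i .
\end{align}
Off the $z_i$, the hyperbolic Laplacian of $G$ is constant, and $\langle G\rangle=0$. Green's formula and~\eqref{green} therefore give
\begin{align*}
\int_{M_\rho}|\nabla G|^2\,\dd A=2\pi\sum_in_i(G_i-n_i\log\rho)+o(1),\qquad\D(G,F)=2\pi\sum_in_iF(z_i)-2\pi d\,\langle F\rangle .
\end{align*}
We substitute $u=F+G$ in Lemma~\ref{energy}. The terms containing $\log\rho$ cancel. Using~\eqref{Fvalue} and letting $\rho\to0$, we find
\begin{align}\label{key}
\D(F)+2\pi\sum_in_iF(z_i)\le4\pi d\,\langle F\rangle .
\end{align}

It remains to bound $\langle F\rangle$. Let $\psi$ be the weight of Lemma~\ref{balance}. By~\eqref{weight} and the definition of $\beta$,
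\begin{align*}
\langle F\rangle\le\langle\psi u\rangle+\sum_in_i\,\beta(z_i)+\sqrt{\D(F)/(\lambda V)} .
\end{align*}
We have $\psi\,|h-a|\le t$, and Lemma~\ref{balance} gives $t^2/\tau^2\le2d\kappa/(1-d\kappa)$. Since $\arsinh$ is concave on $[0,\infty)$, Jensen's inequality yields
\begin{align*}
\langle\psi u\rangle\le\arsinh\frac{\langle\psi\,|h-a|\rangle}{2\tau}\le\arsinh\sqrt{\frac{d\kappa}{2-2d\kappa}} .
\end{align*}
Finally, completing the square gives
\begin{align*}
4\pi d\sqrt{\D(F)/(\lambda V)}-\D(F)\le\frac{4\pi^2d^2}{\lambda V}=\frac{\pi d^2\kappa}2 .
\end{align*}
Inserting these three estimates in~\eqref{key} and dividing by $\pi d$, we arrive at
\begin{align*}
\frac2d\sum_in_iF(z_i)\le4\sum_in_i\,\beta(z_i)+\varepsilon(d\kappa).
\end{align*}
By~\eqref{Fvalue} and $N^2=d\tau^2/\pi$, this is the claimed inequality.
\end{proof}

\section{Effective estimates for the Green's function}\label{s4}
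Embedded discs and cuspidal neighborhoods are both conformal discs in $\overline M$, and we treat them together.

\subsection{Estimates in a conformal disc}

\begin{defn}\label{datum}
A \emph{disc datum} at $z\in M^\circ$ consists of an open set $U\subset\overline M$ containing $z$, a biholomorphic map $\zeta$ from $U$ onto the unit disc with $\zeta(z)=0$, and a bounded function $\varphi\ge0$ vanishing outside $U$. We require $\varphi\,\mu_\hyp$ to be a probability measure which is invariant under rotations of $\zeta$. To a disc datum we attach the numbers
\begin{align*}
\alpha:=\Big|\frac{\dd\zeta}{\dd w_z}(z)\Big|\qquad\text{and}\qquad\xi:=\frac{4\pi}\lambda\int_M\varphi^2\,\mu_\hyp .
\end{align*}
\end{defn}

\begin{lem}\label{robin}
For every disc datum at $z$, we have
\begin{align*}
2g(z,z)+4\beta(z)\le-2\log\alpha+\xi+\sqrt{2\kappa\xi}.
\end{align*}
\end{lem}
\begin{proof}
Let $\nu$ be the distribution of $|\zeta|$ under $\varphi\,\mu_\hyp$. Define $p:=\int\log^+(s/|\zeta|)\,\dd\nu(s)$ on $U$ and $p:=0$ elsewhere, and put $q:=g_z-p$. Then $p\ge0$, $q\in\W$, and $\langle q\rangle=-\langle p\rangle$. The function $q$ is $C^1$ near $z$, because its Laplacian is bounded. For $v\in\W$ which is Lipschitz near $z$, integration in polar coordinates and~\eqref{green} give
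\begin{align}\label{pq}
\D(p,v)=2\pi\Big(v(z)-\int_Mv\,\varphi\,\mu_\hyp\Big),\qquad\D(q,v)=2\pi\int_M(v-\langle v\rangle)\,\varphi\,\mu_\hyp .
\end{align}
Taking $v=q$ in the second identity, and using the Cauchy--Schwarz inequality and~\eqref{poincare}, we get $\D(q)\le\pi\xi$.

By truncation, the second identity also holds for $v=p$. Comparing the two expressions for $\D(p,q)$, we obtain
\begin{align*}
q(z)=\int_Mp\,\varphi\,\mu_\hyp-\langle p\rangle+\langle q\rangle+\frac{\D(q)}{2\pi}\le\iint\log^+\frac s{s'}\,\dd\nu(s)\,\dd\nu(s')-2\langle p\rangle+\frac\xi2 .
\end{align*}
The limit of $p+\log|w_z|$ at $z$ is $\int\log s'\,\dd\nu(s')-\log\alpha$. Since $\log s'+\log^+(s/s')=\log\max\{s,s'\}\le0$, it follows that
\begin{align*}
g(z,z)\le-\log\alpha-2\langle p\rangle+\xi/2 .
\end{align*}
For any weight $\psi$, the inequalities $p\ge0$ and~\eqref{weight} give
\begin{align*}
-\langle\psi g_z\rangle\le-\langle\psi q\rangle\le\langle p\rangle+\sqrt{\pi\xi/(\lambda V)}=\langle p\rangle+\sqrt{\kappa\xi/8}.
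\end{align*}
In $2g(z,z)+4\beta(z)$ the terms $\langle p\rangle$ cancel, and the lemma follows.
\end{proof}

\subsection{Two-sided bounds for the quantities $K_n(z)$}

\begin{prop}\label{twosided}
Let $z\in M^\circ$ and $\lambda V>8\pi n$. Then
\begin{align}\label{Kn}
K_n(z)\ge\frac n\pi\exp\big(-2n\,g(z,z)-4n\,\beta(z)-\varepsilon(n\kappa)\big).
\end{align}
Moreover, for every disc datum at $z$,
\begin{align}\label{Kn2}
\exp\big(-n\xi-n\sqrt{2\kappa\xi}-\varepsilon(n\kappa)\big)\le\frac{\pi K_n(z)}{n\,\alpha^{2n}}\le1 .
\end{align}
\end{prop}
\begin{proof}
Apply Theorem~\ref{main} to the single principal part $w_z^{-n}+\sum_{l<n}b_lw_z^{-l}$ and use~\eqref{dual}. This gives~\eqref{Kn}, and Lemma~\ref{robin} then gives the lower bound in~\eqref{Kn2}.

For the upper bound, let $\omega$ vanish to order at least $n-1$ at $z$, and write $\omega=\sum_{l\ge n}e_l\,\zeta^{l-1}\dd\zeta$ on $U$. Integration over $U$ shows that $\|\omega\|^2\ge\pi|e_n|^2/n$, while $|a_n(\omega)|=\alpha^n|e_n|$.
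\end{proof}

\section{Main results}\label{s5}

\subsection{Main results in the cofinite setting}

\begin{proof}[Proof of Theorem A]
This is~\eqref{Kn} for $n=1$, because $K_1(z)=4S_2^\Gamma(z)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $n=1$, the bounds~\eqref{Kn2} read
\begin{align*}
e^{-\delta(\xi)}\,\frac{\alpha^2}{4\pi}\le S_2^\Gamma(z)\le\frac{\alpha^2}{4\pi}.
\end{align*}
Since $\delta$ is increasing, it suffices to exhibit suitable disc data.

(1) Let $U$ be the hyperbolic disc of radius $r$ about $z$, let $\zeta=\coth(r/2)\,w_z$, and let $\varphi$ be constant on $U$. The volume of $U$ is $4\pi\sinh^2(r/2)$. Hence $\alpha=\coth(r/2)$ and $\xi=1/(\lambda\sinh^2(r/2))$.

(2) We may assume $\sigma=\mathrm{id}$. By Shimizu's lemma, $Q(z'):=e^{2\pi}e^{2\pi\sqrt{-1}\,z'}$ identifies the image $U$ of $\{\mathrm{Im}(z')>1\}\cup\{\infty\}$ with the unit disc. Put $Q_0:=Q(z)$ and $\zeta:=(Q-Q_0)/(1-\overline{Q_0}\,Q)$. Then $|Q_0|=e^{-2\pi(y-1)}$ and
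\begin{align*}
\alpha=\frac{4\pi y\,|Q_0|}{1-|Q_0|^2}=\frac{2\pi y}{\sinh(2\pi(y-1))}.
\end{align*}
Choose $\varphi\,\mu_\hyp=\dd A(\zeta)/\pi$. Since $y\ge2$, we have $|\dd\zeta/\dd Q|\le\coth(\pi)$. At a point of height $y'>1$ this gives
\begin{align*}
\varphi\le4\pi\coth^2(\pi)\,y'^2e^{-4\pi(y'-1)}<13 .
\end{align*}
Therefore $\int\varphi^2\mu_\hyp\le13$ and $\xi\le52\pi/\lambda$.
\end{proof}

\subsection{Main results in the cocompact setting}

\begin{proof}[Proof of Theorem C, part (1)]
Here $V=4\pi(g_\Gamma-1)$, so $\kappa\le1/4$. At any point $z$ we use the disc datum of Theorem~B\,(1) with $r=\ell_\Gamma/2$, so that $C_\Gamma=e^{2\xi+2}$. We have
\begin{align}\label{numbers}
\sqrt{2\kappa\xi}\le\xi+1/8,\qquad\varepsilon(1/4)<7/4,\qquad\varepsilon(1/2)<3 .
\end{align}
Put $\theta_n:=\pi K_n(z)/(n\alpha^{2n})$. Then~\eqref{Kn2} gives
\begin{align*}
C_\Gamma^{-1}\le\theta_1\le1\qquad\text{and}\qquad C_\Gamma^{-2}\le\theta_2\le1 .
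\end{align*}
The first pair of inequalities is the comparison of the metrics.

In the coordinate $w=w_z$ we have $\dd s^2_{\mathrm{can}}=4\pi B\,|\dd w|^2$, where $B=\sum_j|\omega_j/\dd w|^2$. Choose the basis so that $a_1(\omega_j)=0$ for $j\ge2$ and $a_2(\omega_j)=0$ for $j\ge3$. At $w=0$ we then find $B=K_1(z)$ and $\partial_w\partial_{\bar w}\log B=K_2(z)/K_1(z)$. The curvature at $z$ is thus
\begin{align*}
-\frac{\partial_w\partial_{\bar w}\log B}{2\pi B}=-\frac{K_2(z)}{2\pi K_1(z)^2}=-\frac{\theta_2}{\theta_1^2},
\end{align*}
which lies between $-C_\Gamma^2$ and $-C_\Gamma^{-2}$.
\end{proof}

\subsection{Surfaces without a spectral gap}

\begin{proof}[Proof of Theorem C, part (2)]
Fix a compact Riemann surface $E$ of genus one and two points $e_0,e_1\in E$ with local coordinates $t_0,t_1$. Put $E^*:=E\setminus\{e_0,e_1\}$. A line bundle of degree zero is smoothly trivial, so there is a smooth function $\Phi\colon E^*\to\mathbb C^\times$ which equals $1/t_0$ near $e_0$ and $t_1$ near $e_1$. All constants below depend only on these choices.

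For odd $n\ge3$, let $X_n\to E$ be the cyclic cover of degree $n$ on which $h_0:=\Phi^{1/n}$ is single-valued. It is totally ramified over $e_0$ and $e_1$ and unramified elsewhere, so it has genus $n$. Write $X_n=\Gamma\backslash\mathbb H$.

\emph{The systole.} Let $c$ be a shortest closed geodesic on $X_n$, and suppose that $\ell_\Gamma$ is small. By the collar theorem~\cite[Chapter~4]{Buser}, the deck translates of the collar of $c$ are disjoint or equal, and the modulus of the collar tends to infinity as $\ell_\Gamma\to0$. The stabilizer of the collar has odd order, so it acts freely by rotations. The collar therefore contains no ramification point, and it descends to an annulus in $E^*$ of at least the same modulus.

If $\ell_\Gamma$ is below a suitable constant $\ell_0>0$, the Schwarz lemma shows that the core of this annulus is shorter than every closed geodesic in the hyperbolic metric of $E^*$. Being simple, the core then bounds a disc in $E$ containing at most one of $e_0,e_1$. The preimage of this disc is a disjoint union of discs, so $c$ is contractible. This is absurd, and hence $\ell_\Gamma\ge\ell_0$.

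\emph{The value of $S_2^\Gamma$.} Let $z$ be the point above $e_0$. Near $z$, the function $w:=1/h_0$ is a holomorphic coordinate with $w^n=t_0$. The form $\bar\partial h_0=n^{-1}h_0\,\bar\partial\Phi/\Phi$ is supported above a fixed compact subset of $E^*$, where $h_0$ is bounded uniformly in $n$. Since there are $n$ sheets, $\|\bar\partial h_0\|^2=O(1/n)$. By the second equality in~\eqref{stokes}, every holomorphic $\omega$ of norm one satisfies $|(\omega/\dd w)(z)|^2=O(1/n)$.

It remains to compare $w$ with $w_z$. The deck group acts by rotations on the hyperbolic disc of radius $\ell_0/2$ about $z$. The quotient is a unit disc with coordinate $(\coth(\ell_0/4)\,w_z)^n$, and it maps holomorphically to the hyperbolic surface $E\setminus\{e_1\}$. By the Schwarz lemma, $\big(\tanh(\ell_0/4)\,|\dd w/\dd w_z|\big)^n=O(1)$ at $z$. Hence $|\dd w/\dd w_z|=O(1)$ at $z$, and $4S_2^\Gamma(z)=K_1(z)=O(1/n)$.
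\end{proof}

\subsection{Explicit bounds for congruence subgroups}

\begin{cor}\label{cong}
Let $\Gamma\subset\mathrm{PSL}_2(\mathbb Z)$ be a congruence subgroup of index at least $512$. At every point $z$ of injectivity radius at least $r>0$, we have
\begin{align*}
\exp\Big(-2-\frac{11}{\sinh^2(r/2)}\Big)\le4\pi\tanh^2(r/2)\,S_2^\Gamma(z)\le1 .
\end{align*}
\end{cor}
\begin{proof}
Selberg's theorem~\cite{Selberg} gives $\lambda\ge3/16$. Since $V\ge512\pi/3$, we have $\kappa\le1/4$. By~\eqref{numbers}, $\delta(\xi)\le2\xi+2$, and the claim follows from Theorem~B\,(1).
\end{proof}

\section{Appendix}
On an open surface no balancing is needed, and Section~\ref{s3} reduces to a short proof of the following known result. Let $\Omega$ be a Riemann surface with a Green's function, and let $w$ be a local coordinate centered at $z\in\Omega$. Write the Green's function with pole $z$ as $g=-\log|w|-\log c+o(1)$. Let $K$ be the maximum of $|(\omega/\dd w)(z)|^2$ over the holomorphic differentials on $\Omega$ with $\|\omega\|\le1$.

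\begin{thm}[B\l ocki~\cite{Blocki}, Guan--Zhou~\cite{GZ}]
We have $\pi K\ge c^2$.
\end{thm}
\begin{proof}
Both $K$ and $c$ converge along exhaustions, so we may assume that $\Omega$ is a relatively compact domain with smooth boundary. Let $h$ be harmonic on $\Omega\setminus\{z\}$, with boundary values zero and with $h-1/w$ smooth at $z$. Then $\bar\partial h=\bar\eta$ with $\eta$ holomorphic. We have $\eta\ne0$, since a non-zero meromorphic function cannot vanish on the boundary. As in~\eqref{stokes}, $\|\eta\|^2=\pi|(\eta/\dd w)(z)|$, and so $\tau^2:=\|\eta\|^2/\pi\le\pi K$.

Put $H:=h/\tau$ and $u:=\arsinh(|H|/2)$. Lemma~\ref{energy} holds with $d=1$ and $c_1=1$, because $H^*\theta$ vanishes on $\partial\Omega$. The function $F:=u-g$ vanishes on $\partial\Omega$, so $\D(g,F)=2\pi F(z)$, and the derivation of~\eqref{key} gives $\D(F)+2\pi F(z)\le0$. Since $F(z)=\log(c/\tau)$, we conclude that $c^2\le\tau^2\le\pi K$.
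\end{proof}

\end{document}
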